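\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Stability of Minkowski space for the Einstein--Boltzmann system without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Einstein--Boltzmann system is studied for massive particles with long range interactions, whose cross section is not integrable in the scattering angle. Every singularity $\vartheta^{-2-2s}$ with $0<s<1$ is allowed. It is proved that small asymptotically flat data, with matter of compact spatial support and without symmetry, have a future geodesically complete development which converges to Minkowski space.
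\end{abstract}

\section{Introduction}

This paper shows that a dilute self-gravitating cloud disperses, and that its spacetime becomes flat, when the particles collide through long range forces. The exact result is Theorem \ref{main} below.

The speed of light, the particle mass and $8\pi G$ are set to one. The metric is $g=\eta+h$, where $\eta=\mathrm{diag}(-1,1,1,1)$ is used to move indices and $h$ is small. The matrix $(1+\eta^{-1}h)^{-1/2}=1+\beta$ defines an orthonormal frame $e_\alpha=\pa_\alpha+\beta_\alpha{}^\mu\pa_\mu$, with connection coefficients $\omega_{\alpha\mu\nu}=g(\nabla_{e_\alpha}e_\nu,e_\mu)$. In this frame the momenta lie on the hyperboloid $p^0=\sqrt{1+|p|^2}$. Its invariant measure is $d\pi=dp/p^0$, its Lorentz generators are $V_{\mu\nu}=p_\mu\pa_{p^\nu}-p_\nu\pa_{p^\mu}$, and $\hat p=p/p^0$. The system for $g$ and the distribution function $f(t,x,p)\ge0$ is
\begin{equation}\label{EB}
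\Ric(g)=\Theta,\qquad Xf=Q(f,f),
\end{equation}
where
\[
\Theta(e_\mu,e_\nu)=\int(p_\mu p_\nu+\tfrac12\eta_{\mu\nu})f\,d\pi,\qquad
X=p^\alpha e_\alpha+\tfrac12p^\alpha\omega_\alpha{}^{\mu\nu}V_{\mu\nu},
\]
\[
Q(a,F)(p)=\iint_0^{\pi/2}B(\rho,\vartheta)\Av\big[a(q')F(p')-a(q)F(p)\big]\sin\vartheta\,d\vartheta\,d\pi_q .
\]
Here $\rho^2=(p-q)^\mu(p-q)_\mu$, $B=\rho\sqrt{4+\rho^2}\,\sigma(\rho,\vartheta)$, and $\sigma\ge0$ is the cross section. The outgoing four-momenta are
\begin{equation}\label{post}
p'=c^2p+\xi^2q+c\xi\rho\,\mathbf e,\quad q'=p+q-p',\qquad c=\cos\tfrac\vartheta2,\quad \xi=\sin\tfrac\vartheta2,
\end{equation}
and $\Av$ is the mean over the circle of unit vectors $\mathbf e$ orthogonal to $p$ and $q$. As usual for identical particles, $\vartheta\le\pi/2$. The assumption on the cross section is
\begin{equation}\label{sigma}
\sigma+\rho|\pa_\rho\sigma|\le \mathrm{const}\,(1+\rho^{-b})\,\vartheta^{-2-2s},\qquad 0<s<1,\quad 1\le b<\tfrac52 .
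\end{equation}
No lower bound is required. The cross sections $\rho^{-4/m}\vartheta^{-2-2/m}$, modelled on the potentials $r^{-m}$, are included for all $m>8/5$.

Put $r=|x|$, $u=t-r$, $v=t+r$ and $\ju=1+|u|$. The conditions on the data are listed after the theorem.

\begin{Theorem}\label{main}
Assume (\ref{sigma}) and fix $0<\gamma<1/2$, $\alpha_0>0$. There is an integer $N_0$ such that the following holds for every small enough $\kappa>0$ and then every small enough $\ep>0$. Let $(\bar g,\bar k,f^{\rm in})$ solve the constraint equations on $\R^3$ and satisfy (D1)--(D3). Up to a diffeomorphism, these data are attained at $t=4$ by a $C^{10}$ solution of (\ref{EB}) on $[4,\infty)\times\R^3$. All causal geodesics are future complete, $f\ge0$, $f=0$ for $u\le2$, and
\[
|h|+\ju|\pa h|\ls\ep\, v^{-1+\kappa},\qquad |\Theta|\ls\ep^2t^{-3}.
\]
In the gauge (\ref{gauge}) it is the only solution with $f=0$ for $u\le1$ whose energies $E$ and $\cE_N$, defined in section 2, are finite on bounded time intervals.
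\end{Theorem}

The data are smooth. For some $M$, and for all multi-indices $\mathbf m$, it is required that
\begin{itemize}
\item[(D1)] $\big|\pa^{\mathbf m}\big(\bar g_{ij}-(1+\frac{2M}{\sqrt{1+r^2}})\delta_{ij}\big)\big|+(1+r)|\pa^{\mathbf m}\bar k|\le c_{\mathbf m}(1+r)^{-1-2\gamma-|\mathbf m|}$,
\item[(D2)] $f^{\rm in}\ge0$, $f^{\rm in}=0$ for $r\ge1$, and $|\pa^{\mathbf m}_{x,p}f^{\rm in}|\le c_{\mathbf m}e^{-\alpha_0p^0}$,
\item[(D3)] $|M|\le\ep^2$, all $c_{\mathbf m}$ are finite, and $c_{\mathbf m}\le\ep^2$ for $|\mathbf m|\le N_0$.
\end{itemize}
For an example without symmetry, take a small smooth $\varrho\ge0$ supported in the unit ball and $\phi=1+(4\pi r)^{-1}*\varrho$. Then set $\bar g=\phi^4\delta$, $\bar k=0$ and $f^{\rm in}=\mathrm{const}\,\phi^{-5}\varrho e^{-p^0}$.

Constants implied by $\ls$ may depend on $\kappa$, but not on $\ep$, on time, or on the truncation introduced below. In exponents, $C$ is an absolute constant. The symbol $t^{m+}$ means $t^{m+C'\kappa}$ with $C'$ depending only on $s,b$, and $\kappa$ is so small that each such $C'\kappa$ is below $\frac14\min(\gamma,\frac52-b)$. Finally $N=20$, $\delta=\kappa/12$, and $\|\cdot\|$ is the $L^2_x$ norm.

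Some comments on earlier work are in order. Local existence for (\ref{EB}) goes back to \cite{BCB}. Lee and Rendall \cite{LeR} stressed that its hypotheses on the kernel are restrictive, and posed the problem of treating physical cross sections. Global results are available under spatial homogeneity, for instance \cite{LN}, and on fixed cosmological backgrounds \cite{STV}. Without collisions, Minkowski space is stable by \cite{FJS,LT,W}. Without gravity, stability of vacuum is known for the relativistic Vlasov--Maxwell--Boltzmann system with cutoff \cite{CL}, and for the non-relativistic Landau and non-cutoff Boltzmann equations with moderately soft potentials \cite{Lu,Ch}. The relativistic equation without cutoff was solved near equilibrium in \cite{JS}. For non-cutoff cross sections I know of no earlier existence theorem for (\ref{EB}) without symmetry, even locally in time.

The method comes from Calogero's study of the Newtonian limit \cite{Ca}. There, momentum regularity is propagated by the invariance group of the collision operator. An exponential weight with decreasing inverse temperature pays for unbounded coefficients. Phase space is split at a slowly growing radius, beyond which the decay of $f$ beats the Gr\"onwall factor. Here the group is the Lorentz group, the radius is a small power of $t$, and the weight also measures how far a particle's world line passes from the origin.

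Several other tools are borrowed. The treatment of the metric follows \cite{LR,LT}, in coordinates adapted to the Schwarzschild cones as in \cite{KL}. The Leibniz rule (\ref{leib}) is in \cite{CL}, and (\ref{adj}) is a relativistic form of the cancellation lemma \cite{ADVW}. Hierarchies of weights and integration by parts in the worst commutator are used in \cite{Lu,Ch,HST}. Letting the derivatives of $f$ grow and recovering sharp decay only for moments is an idea of \cite{Bi}. Lemma \ref{energy}(b) is a Klainerman--Sideris estimate \cite{KS}, used as elliptic estimates are used for dust \cite{HS}.

The theorem does not cover the Coulomb case, the Landau equation, cross sections growing at high energy, or matter of unbounded spatial support.

\section{Proof of the main theorem}

Let $g_M=(1-2M/R)(dr^2-dt^2)+R^2g_{S^2}$, with $r=R+2M\log(R-2M)$, be the Schwarzschild metric. Put $\mathring h=\chi(r/t)(g_M-\eta)$, where $\chi$ is smooth, $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Let $\mathring g=\eta+\mathring h$ and $k=g-\mathring g$. Then
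\[
|\pa^j\mathring h|\ls\ep^2v^{-1-j}\log v,
\]
and $\Ric(\mathring g)$ is supported in $t/4\le r\le t/2$. Take a radial diffeomorphism which is the identity on the unit ball and, far out, sends the isotropic Schwarzschild radius to $r$. It turns (D1) into the same bound, up to a constant, with $\mathring g_{ij}|_{t=4}$ as reference metric.

With $2\Gamma_{\mu\alpha\lambda}[h]=\pa_\alpha h_{\mu\lambda}+\pa_\lambda h_{\mu\alpha}-\pa_\mu h_{\alpha\lambda}$, the gauge is
\begin{equation}\label{gauge}
\Gamma_\mu(g):=g^{\alpha\lambda}\Gamma_{\mu\alpha\lambda}[h]=\Gamma_\mu(\mathring g),\qquad k_{0\mu}|_{t=4}=0.
\end{equation}
Together with $\bar g,\bar k$ it determines $k$ and $\pa_tk$ at $t=4$. Apply the identity
\[
\Ric_{\mu\nu}=-\tfrac12g^{\alpha\lambda}\pa_\alpha\pa_\lambda g_{\mu\nu}+\nabla_{(\mu}\Gamma_{\nu)}+g^{\alpha\alpha'}g^{\lambda\lambda'}(\pa_\alpha g_{\lambda\mu}\pa_{\alpha'}g_{\lambda'\nu}-\Gamma_{\mu\alpha\lambda}\Gamma_{\nu\alpha'\lambda'})
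\]
to $g$ and to $\mathring g$, and subtract. This gives the reduced equation
\begin{equation}\label{red}
\widetilde\Box k:=g^{\alpha\lambda}\pa_\alpha\pa_\lambda k=\mathcal N(k,k)+\mathcal R+2\Ric(\mathring g)-2\Theta,
\end{equation}
where $\mathcal N_{\mu\nu}(k,l)=2\pa^\alpha k_{\lambda\mu}\pa_\alpha l^\lambda{}_\nu-2\Gamma_{\mu\alpha\lambda}[k]\Gamma_\nu{}^{\alpha\lambda}[l]$. The term $\mathcal R$ is a sum of products $O(h)\pa k\,\pa k$, $O(1)\pa\mathring h\,\pa k$ and $O(k)(\pa^2\mathring h+\pa\mathring h\,\pa\mathring h)$, with smooth coefficients.

Replace $\sigma$ by $\sigma\mathbf 1_{\vartheta\ge1/n}$. Proposition \ref{local} in section 3 provides a smooth local solution, for which all norms used below are finite. It will be estimated uniformly in $n$.

Let $Z$ range over $\pa_\mu$, $Z_{\mu\nu}=x_\mu\pa_\nu-x_\nu\pa_\mu$ and $S=x^\mu\pa_\mu$. Let $D$ range over their lifts $\pa_\mu$, $D_{\mu\nu}=Z_{\mu\nu}+V_{\mu\nu}$ and $S$. The Lorentz invariance of $Q$ and $d\pi$ gives
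\begin{equation}\label{leib}
DQ(a,F)=Q(Da,F)+Q(a,DF),\qquad Z\int F\,d\pi=\int DF\,d\pi .
\end{equation}
A word $I$ in these fields has $\flat I$ translations and $\sharp I$ other letters. The notation $J\subset I$ refers to subwords and $J\sqcup K=I$ to complementary subwords. For a tensor $h$, $h^I$ is obtained by Lie differentiation, except that $S$ acts componentwise.

Write $\pa_\mu=\ell_\mu\pa_t+\pb_\mu$ with $\ell=du$, so that $\pb$ is tangent to the outgoing cones. The standard inequalities
\begin{equation}\label{KS}
v|\pb\varphi|+\ju|\pa\varphi|\ls\sum|Z\varphi|,\qquad
v^2\ju|\varphi|^m\ls\sum_{|I|\le4-m}\|Z^I\varphi\|_{L^m}^m\quad(m=1,2)
\end{equation}
will be used \cite{H}. The second is Sobolev's inequality on boxes of size $\ju\times v\times v$.

In the region $u\ge1$ define $\tau=\sqrt{t^2-r^2}\in[\sqrt t,t]$, $z=x-t\hat p$, and
\[
\zeta=\big(1+|z|^2+(z\cdot p)^2\big)^{1/2}=\big(1+(x_\mu p^\mu)^2-\tau^2\big)^{1/2},\qquad
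\Lambda=1+\tau^{-\kappa}p^0+\tau^{-2\kappa}\zeta .
\]
Then $p^\mu\pa_\mu\zeta=D_{\mu\nu}\zeta=0$ and $|\pa\zeta|\le2p^0$. Moreover $u\ge t/(2(p^0)^2)-|z|$, each $Dz$ is affine in $z$ with coefficients polynomial in $\hat p$, and $Vz=O(t)$. Hence, for $j\le2$ and $|I|\le3$,
\begin{equation}\label{wt}
t/u\ls(p^0)^2\zeta\ls t^{4\kappa}\Lambda^3,\qquad |V^jD^I\Lambda|\ls t^j(p^0\zeta)^C .
\end{equation}
Since $dq=(q^0)^5d\hat q$ and $\zeta(q)\ge t|x/t-\hat q|$, one has for $0\le m<3$ and $\lambda>0$
\begin{equation}\label{vol}
\sup_p\int(1+|\hat p-\hat q|^{-m})e^{-\lambda\sqrt{\Lambda(q)}}dq\ls t^{m-3+}.
\end{equation}

The first two lemmas concern collisions at a fixed point with $u\ge1$. In both, $W=\Lambda^de^{\sqrt\Lambda}$ with $d\ge0$, and a prime denotes evaluation at $p'$.

\begin{Lemma}\label{weight}
(a) $\sqrt{\Lambda'}\le\sqrt\Lambda+\sqrt{\xi\Lambda(q)}$ and $\Lambda\ls\Lambda'+\Lambda(q)$.

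(b) If $\vartheta\le\frac14$, then $\Av W'^2-W^2\ls t^{0+}\vartheta^2W^2e^{0.8\sqrt{\Lambda(q)}}$.
\end{Lemma}
\begin{proof}
Let $\cK$ be an affine function of the four-momentum, non-negative on the hyperboloid. By (\ref{post}),
\[
\cK'=c^2\cK+\xi^2\cK(q)+c\xi\,\Xi,\qquad \Av\Xi=0 .
\]
Formula (\ref{post}) gives a point of the hyperboloid for every $(c,\xi)$ on the unit circle. The quadratic form above is therefore non-negative, so that $\Xi^2\le4\cK\cK(q)$ and
\begin{equation}\label{sqrt}
\big|\sqrt{\cK'}-c\sqrt{\cK}\big|\le\xi\sqrt{\cK(q)} .
\end{equation}
Apply this to $p^0$ and to $\cK_1=-x_\mu p^\mu/\tau-1$. One has
\[
\zeta^2=1+\tau^2(\cK_1^2+2\cK_1)=1+\tau^2\Phi(\sqrt{\cK_1})^4,\qquad\Phi(y)=(y^4+2y^2)^{1/4}.
\]
The function $\Phi$ is increasing and subadditive, and $\Phi(\xi y)\le\sqrt\xi\,\Phi(y)$. Thus $\sqrt{\zeta'}\le\sqrt\zeta+\sqrt{\xi\zeta(q)}$, and Minkowski's inequality gives the first claim in (a). Since $\tau\ge1$, $\zeta$ is a concave increasing function of $\cK_1$, with slope at most $\tau^2$. The second claim then follows from the other half of (\ref{sqrt}).

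For (b) fix $p$ and take $\cK=\tau^{-\kappa}p^0+\tau^{-2\kappa}\lambda\cK_1$, where $\lambda$ is that slope at $p$. Concavity gives $\Lambda'-\Lambda\le\cK'-\cK$ and $\cK(p)\le\Lambda(p)$. Also $\cK(q)\le m:=q^0+\zeta(q)^2$. Now $\log W=\Psi(\Lambda)$, with $\Psi$ concave and $0\le d\Psi/d\Lambda\ls\Lambda^{-1/2}$. Therefore
\[
\log(W'/W)\le O(\vartheta^2m)+\vartheta\,\Xi_1,\qquad \Av\Xi_1=0,\quad|\Xi_1|\ls\sqrt m .
\]
If $\vartheta m\le1$, exponentiation gives $\Av W'^2-W^2\ls\vartheta^2m^2W^2$. Otherwise use $1\le\vartheta^2m^2$ and (a), noting that $2\sqrt\xi<0.71$.
\end{proof}

Define
\[
[a]=\sup_p\int(1+|\hat p-\hat q|^{1-b})e^{0.9\sqrt{\Lambda(q)}}|a(q)|\,dq,\qquad
\cB_{\cW}(a;F,G)=\int Q(a,F)\,G\,\cW\,d\pi,
\]
\[
|F|_0=\|WF\|_{L^2_p},\qquad |F|_j=|\Lambda^{d_0}F|_0+\sum_{1\le i\le j}t^{-i}|V^iF|_0\quad(j=1,2).
\]
By (\ref{vol}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{bra}
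[a]\ls t^{b-5/2+}\|e^{0.95\sqrt\Lambda}a\|_{L^2_p}.
\end{equation}

\begin{Lemma}\label{coll}
If $d_0$ is large enough, depending only on $s$, then $\cB=\cB_{W^2}$ satisfies
\begin{itemize}
\item[(a)] $|\cB(a;F,G)|\ls t^{0+}[a]\,|F|_2|G|_0$,
\item[(b)] $\cB(a;F,F)\ls t^{0+}[a]\,|F|_0^2$ if $a\ge0$,
\item[(c)] $|\cB(a;F,G)-\cB(a;G,F)|\ls t^{0+}[a]\,|F|_1|G|_0$,
\item[(d)] $|\cB_\cW(a;F,F)|\ls t^{0+}[a]\,|F|_1^2$ for $\cW=W^2$ and $\cW=D(W^2)$.
\end{itemize}
\end{Lemma}
\begin{proof}
Fix $q$ and use polar coordinates $(\rho,\mathbf n)$ about $q$ on the hyperboloid. The distance to $q$ is $2\operatorname{arsinh}(\rho/2)$, and $d\pi=\rho^2m(\rho)\,d\rho\,d\mathbf n$ with $m(\rho)=\sqrt{1+\rho^2/4}$. Let $p[\lambda,\psi]$ be the point of radius $\lambda\rho$ whose direction makes the angle $\psi$ with $\mathbf n$, with azimuth $\mathbf e$.

By (\ref{post}), $\rho(p',q)=c\rho$ and $\rho(p',p)=\xi\rho$. The hyperbolic law of cosines gives $p'=p[c,\psi_1]$ with $\sin\psi_1=\xi/m(c\rho)$. Spherical means are self-adjoint, so the substitution $\rho\to\rho/c$ yields
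\begin{equation}\label{adj}
\int BF\Av G'\,d\pi_p=\int\tilde B\,G\Av\tilde F\,d\pi_p,\qquad
\tilde B=\frac{B(\rho/c,\vartheta)\,m(\rho/c)}{c^3m(\rho)} .
\end{equation}
Here $\tilde F=F(\tilde p)$, $\tilde p=p[1/c,\psi_2]$ and $\sin\psi_2=\xi/m(\rho)$. Note that $p$ is an outgoing momentum for the pair $(\tilde p,q)$, and that $|\psi_1-\psi_2|\ls\vartheta^3$. With $\bar B=\rho^{1-b}+\rho^2$, assumption (\ref{sigma}) gives
\[
B+\tilde B\ls\vartheta^{-2-2s}\bar B,\qquad|\tilde B-B|\ls\vartheta^{-2s}\bar B .
\]

One has $|\hat p-\hat q|\le\rho\le p^0q^0|\hat p-\hat q|$ and $\rho^2\le4p^0q^0$. Hence $\bar B\ls p^0q^0(1+|\hat p-\hat q|^{1-b})$. For constant $\lambda\in[\frac12,2]$ and any $\psi=\psi(\rho)$, the map $G\mapsto(\Av G(p[\lambda,\psi])^2)^{1/2}$ is bounded on $L^2(\bar B\,d\pi_p)$. Consequently
\begin{equation}\label{schur}
\iint\bar B\,e^{0.9\sqrt{\Lambda(q)}}|a(q)|\Av|G_1(p[\lambda_1,\psi])G_2(p[\lambda_2,\psi_*])|\,d\pi_pd\pi_q\ls[a]\|G_1\|_{L^2_p}\|G_2\|_{L^2_p}
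\end{equation}
for any two such maps.

With $d\Sigma=a(q)\sin\vartheta\,d\vartheta\,d\pi_pd\pi_q$, the weak form of $Q$ reads
\[
\cB_\cW(a;F,G)=\int BF\Av(\cW'G'-\cW G)\,d\Sigma .
\]
Since $\sqrt\xi<0.85$, Lemma \ref{weight}(a) and (\ref{schur}) bound the part $\vartheta\ge\frac14$ of this integral by $[a]|F|_0|G|_0$. If $\cW=D(W^2)$, the bound is $t^{0+}[a]|F|_1|G|_0$. This suffices in all four claims, so let $\vartheta\le\frac14$. By (\ref{adj}),
\begin{align}
\cB_\cW(a;F,G)&=\int\cW G\Av(\tilde B\tilde F-BF)\,d\Sigma,\label{i1}\\
\cB_\cW(a;F,G)-\cB_\cW(a;G,F)&=\int G\Av(\tilde B\cW\tilde F-B\cW'F')\,d\Sigma,\label{i2}\\
2\cB_\cW(a;F,F)&=\int\big\{(\tilde B-B)\cW F^2+BF^2(\Av\cW'-\cW)\nonumber\\
&\qquad\qquad-B\Av\cW'(F'-F)^2\big\}\,d\Sigma.\label{i3}
\end{align}
If $a\ge0$ and $\cW=W^2$, the last term of (\ref{i3}) is non-positive. Lemma \ref{weight}(b) then proves (b).

For the other claims put $P=p^0q^0\zeta(p)\zeta(q)$, so that $t\rho\ls P$. Split the integrals at $\vartheta=P^{-L}$, with $L$ large.

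Suppose $\vartheta\le P^{-L}$. The points $p,p',\tilde p$ are joined by arcs of the curves $\lambda\mapsto p[\lambda,\psi]$ and $\psi\mapsto p[\lambda,\psi]$. These curves have speed and acceleration $\ls\rho\,m(\rho)^3\ls P^C/t$. By (\ref{wt}), $P$ and $W$ stay comparable along the arcs to their values at $p$. The radial displacements and $\psi_1-\psi_2$ are $O(\vartheta^2)$, and the term linear in $\psi$ has zero mean. Taylor's formula therefore gives
\begin{gather*}
|F'-F|\ls\vartheta P^CF_1,\qquad|\tilde F-F'|\ls\vartheta^2P^CF_1,\\
|\Av F'-F|+|\Av\tilde F-F|\ls\vartheta^2P^C\Av F_2 .
\end{gather*}
Here $F_j$ is the sum of the means of $\sum_{i\le j}t^{-i}|V^iF|$ over the arcs. The same bounds hold for $\cW$, with $W^2$ in place of $F_j$. In (\ref{i2}) write
\[
\cW\tilde F-\cW'F'=\cW(\tilde F-F')+(\cW-\cW')(F'-F)+(\cW-\cW')F .
\]
Up to the factor $\bar B\vartheta^{-2s}P^CW^2$, the integrands of (\ref{i1}), (\ref{i2}), (\ref{i3}) are then bounded by the means of $|G|(F_2+|\tilde F|)$, $|G|(F_1+|F|+|\tilde F|)$ and $F^2+F_1^2$. Now $P^C\le\vartheta^{-C/L}$. Choose $L$ so that $\vartheta^{1-2s-C/L}$ is integrable, and apply (\ref{schur}).

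Suppose $\vartheta\ge P^{-L}$. Estimate every term separately, using $1\le\vartheta^2P^{2L}$. By Lemma \ref{weight}(a), the weights and the powers of $\Lambda(p)$ can be moved to the point at which $F$ is evaluated. This costs at most $t^{0+}e^{0.8\sqrt{\Lambda(q)}}$. For $d_0\ge4L+C$, (\ref{schur}) completes the proof.
\end{proof}

The rest of the proof is a continuity argument. Let $w=1+\ju^{-1}$ for $u\ge0$ and $w=1+\ju^{1+2\gamma}$ for $u\le0$. Put $\|\varphi\|_w=\|w^{1/2}\varphi\|$ and $w_u=dw/du$, and note that $w\ju^{-2}\ls-w_u\ls w\ju^{-1}$. Define
\[
E_I(t)^2=\sup_{t'\le t}\|\pa k^I(t')\|_w^2+\int_4^t\big\||w_u|^{1/2}\pb k^I\big\|^2dt',\qquad
E=\sum_{|I|\le N}E_I,\quad E_*=\sum_{I\in\mathcal A}E_I .
\]
The set $\mathcal A$ consists of the words of length less than $N$ and those of length $N$ which contain $S$. It is closed under taking subwords. For the matter put
\[
W_i=\Lambda^{(N-i)d_0}e^{\sqrt\Lambda},\quad\Omega_I=\tau^{-\kappa(1+\sharp I)}W_{|I|},\quad
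\cE_j(t)^2=\sup_{t'\le t}\sum_{|I|\le j}\|\Omega_ID^If(t')\|_{L^2_{x,p}}^2 .
\]
At $t=4$ the time derivatives are computed from the equations. By (\ref{leib}) and Lemma \ref{coll}(a), each costs a fixed number of derivatives of the data and a power of $p^0$, uniformly in $n$. So for $N_0$ large, all these quantities are initially $O(\ep^2)$. Assume that on $[4,T]$
\begin{itemize}
\item[(B1)] $E_*\le\ep t^\delta$ and $E\le\ep t^{\gamma/2}$,
\item[(B2)] $\|\Theta^I\|\le\ep t^{-3/2}$ for $|I|\le N-1$, and $|\Theta^I|\le\ep t^{-3}$ for $|I|\le N-3$,
\item[(B3)] $\cE_{N-5}\le\ep$, and $f=0$ for $u\le1$.
\end{itemize}

Some algebra is needed first. For a symmetric tensor $l$ put $\dot l=\pa_tl$ and
\[
\cG[l]=|\pb l|+\sum_\mu|\pa^\alpha l_{\alpha\mu}-\tfrac12\pa_\mu\tr l| .
\]
Then
\begin{equation}\label{n1}
\dot l_{\mu\nu}\ell^\nu=\tfrac12\ell_\mu\tr\dot l+O(\cG[l]),\qquad|\dot l_{\ell\ell}|+|\pa_r(l_{\ell\ell})|\ls\cG[l].
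\end{equation}
Replace $\pa$ by $\ell\pa_t$ in $\mathcal N$ and use (\ref{n1}). The first term of $\mathcal N$ drops out, and the second becomes $-\frac12\ell\otimes\ell\,(\dot k\cdot\dot l-\frac12\tr\dot k\tr\dot l)$. Expanding in a null frame and using (\ref{n1}) again gives
\begin{equation}\label{n2}
\mathcal N(k,l)=-\tfrac12\,\ell\otimes\ell\;\Pi\dot k\cdot\Pi\dot l+O\big(\cG[k]|\pa l|+|\pa k|\cG[l]\big),
\end{equation}
where $\Pi$ projects onto the spheres of constant $t,r$. By (\ref{KS}), any tensor $H$ satisfies
\begin{equation}\label{n3}
|H^{\mu\nu}\pa_\mu\pa_\nu\varphi|\ls\big(\ju^{-1}|H_{\ell\ell}|+v^{-1}|H|\big)\sum_{|J|\le1}|\pa Z^J\varphi| .
\end{equation}
Below $H=g^{-1}-\eta^{-1}=-h+O(h^2)$ and $\cD_j=\sum_{|J|\le j}(|\pa k^J|+\ju^{-1}|k^J|)$.

\begin{Lemma}\label{decay}
The following hold for $h$, and also for $k$:
\begin{align*}
&|h^I|\ls\ep v^{-1+3\delta}\ju^{-\flat I}&&(|I|\le N-4),\\
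&\cG[h^I]\ls\ep v^{-2+6\delta}\ju^{-\flat I},\qquad|h^I_{\ell\ell}|\ls\ep v^{-1-\gamma+6\delta}\ju&&(|I|\le N-5).
\end{align*}
Moreover $f=0$ for $u\le2$.
\end{Lemma}
\begin{proof}
Apply (\ref{KS}) to $\pa k^I$ multiplied by a smooth version of $w^{1/2}$, and integrate in $r$ from infinity. This gives
\begin{equation}\label{weak}
\cD_{N-3}\ls\ep v^{-1+\delta}\ju^{-1/2}\quad(u\ge0),\qquad\cD_{N-3}\ls\ep v^{-1+\delta}\ju^{-1-\gamma}\quad(u\le0).
\end{equation}
Let $|I|\le N-4$, and let $\chi_1(u)$ be a cutoff equal to $0$ for $u\le0$ and to $1$ for $u\ge1$. One has
\[
\Box(\chi_1\varphi)=\chi_1\Box\varphi-2\frac{d\chi_1}{du}(\pa_t+\pa_r+r^{-1})\varphi .
\]
So (\ref{red}), (\ref{KS}), (\ref{weak}) and (B2) give $|\Box(\chi_1k^I)|\ls\ep t^{-2+2\delta}\ju^{-1}\mathbf 1_{u\ge0}$. The fundamental solution is positive, and comparison with the radial solution yields
\[
|\chi_1k^I|\ls\frac{\ep^2}t+\frac\ep r\int_{t-r}^{t+r}\!\int_0^t\frac{du'\,dv'}{(1+v')^{1-2\delta}(1+u')}\ls\ep t^{-1+3\delta}.
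\]
Each translation gains a factor $\ju^{-1}$ by (\ref{KS}). This proves the first estimate.

The gauge condition reads $\pa^\alpha k_{\alpha\mu}-\frac12\pa_\mu\tr k=O(h)\pa k+O(k)\pa\mathring h$. Differentiate it, with $S+1$ in place of $S$. This gives the second estimate, and also
\begin{equation}\label{G}
\cG[k^I]\ls|\pb k^I|+\ep v^{-1+3\delta}\cD_{|I|}\qquad(|I|\le N).
\end{equation}
For $u\le0$ and $|I|\le N-5$, (\ref{weak}) shows that $\cG[k^I]\ls\ep v^{-2+6\delta}\ju^{-\gamma}$. Integrating (\ref{n1}) from $r=\infty$ gives the third estimate for $k$.

For all $|I|\le N$ one has
\begin{equation}\label{ring}
|\mathring h^I_{\ell\ell}|\ls\ep^2\ju v^{-2}\log v .
\end{equation}
This is clear if $\flat I>0$. If $\flat I=0$, note that $\mathring h(S,S)=2M(t^2-r^2)/R$ near the cone $u=0$. The letters of $I$ are tangent to this cone and commute with $S$. Hence $\mathring h^I_{\ell\ell}$ vanishes on it, and (\ref{ring}) follows.

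Finally, the bound on $h_{\ell\ell}$ makes the hypersurface $u=2+(t/4)^{-\gamma/2}$ spacelike. The support of $f$ starts in $u\ge3$ and cannot cross it.
\end{proof}

\begin{Lemma}\label{energy}
(a) For $|I|\le N$,
\[
E_I(t)\ls\ep^2+\sum_{J\subset I}\int_4^t\Big(\frac\ep{t'}E_J+\|\Theta^J\|\Big)dt' .
\]
(b) The function $\cH=\sum_{|I|\le N}(|\pa h^I|+t^{-1}|h^I|)$ satisfies $\|(u/t)^2\cH\|_{L^2(u\ge1)}\ls\ep t^\delta$.
\end{Lemma}
\begin{proof}
Differentiate (\ref{red}), with $S+2$ in place of $S$. In each product at most one factor is not covered by Lemma \ref{decay}. By (\ref{n2}), (\ref{n3}), (\ref{G}) and (\ref{ring}),
\begin{equation}\label{comm}
\widetilde\Box k^I=-\tfrac12\ell\otimes\ell\sum_{J\sqcup K=I}\Pi\dot k^J\cdot\Pi\dot k^K+R^I+O\Big(\sum_{J\subset I}|\Theta^J|\Big),
\end{equation}
where
\begin{align*}
|R^I|\ls{}&\ep v^{-1-\gamma+6\delta}\cD_{|I|}+\ep^2t^{-3}\log t\;\mathbf 1_{r\le t/2}\\
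&+\ep v^{-1+3\delta}\sum_{|J|\le|I|}\big(\ju^{-1}|\pb k^J|+\ju^{-2}|k^J_{\ell\ell}|\big).
\end{align*}

Let $|I|\le N-6$. Since $\Pi(\ell\otimes\ell)=0$, it follows that $|\Pi\Box k^I|\ls\ep v^{-2-\gamma+9\delta}$. The projection commutes with $\pa_t$ and $\pa_r$, and
\[
(\pa_t+\pa_r)(\pa_t-\pa_r)(r\varphi)=r^{-1}\Delta_{S^2}\varphi-r\Box\varphi .
\]
Integrate along outgoing rays, starting from $r=t/2$ or from $t=4$. This gives
\begin{equation}\label{sharp}
|\Pi\dot k^I|\ls\ep/t\qquad(|I|\le N-6).
\end{equation}
In $r\le t/2$ this is already contained in Lemma \ref{decay}.

Two Hardy inequalities are used for $R^I$:
\[
\|\ju^{-1}\varphi\|_w\ls\|\pa_r\varphi\|_w,\qquad
\|v^{-1+3\delta}\ju^{-2}\varphi\|_w\ls t^{-1/2-\gamma+3\delta}\big\||w_u|^{1/2}\pa_r\varphi\big\| .
\]
For the first, integrate $\pa_r(r^2\Phi\varphi^2)$, with $\Phi=\ju^{-1}$ for $u\ge0$ and $\Phi=\ju^{2\gamma}$ for $u\le0$. For the second, the Cauchy--Schwarz inequality on each ray gives
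\[
r^2\varphi^2\ls\big(v^{1-2\gamma}+\ju^3\mathbf 1_{u>0}\big)\int|w_u|(\pa_r\varphi)^2r^2dr ;
\]
multiply by $wv^{-2+6\delta}\ju^{-4}$ and integrate. With (\ref{n1}), (\ref{G}) and (B1), these inequalities give
\[
\|R^I\|_w\ls\ep^2t^{-1-\gamma/4}+\ep t^{-1/2-\gamma+3\delta}\sum_{|J|\le N}\big\||w_u|^{1/2}\pb k^J\big\| .
\]
Summation over dyadic time intervals shows that $\int_4^T\|R^I\|_wdt\ls\ep^2$.

Now multiply $\widetilde\Box\varphi$ by $w\pa_t\varphi$ and integrate. The flat part gives the energy and the positive term $\frac12|w_u||\pb\varphi|^2$. The bulk terms containing $H$ are bounded by
\[
\big(w|\dot H_{\ell\ell}|+w|\pb H|+|w_uH_{\ell\ell}|\big)|\pa\varphi|^2+\big(w|\pa H|+|w_uH|\big)|\pb\varphi||\pa\varphi| .
\]
By Lemma \ref{decay} this is $\ls\ep t^{-1-\gamma/2}w|\pa\varphi|^2+\ep|w_u||\pb\varphi|^2$. Hence $E_I\ls\ep^2+\int\|\widetilde\Box k^I\|_wdt$, and (a) follows from (\ref{comm}) and (\ref{sharp}).

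For (b) let $\varphi=k^J$ with $|J|\le N-1$, and put $y=x/t$, $\varrho=1-|y|^2$. Use $\pa S\varphi$ to eliminate time derivatives. In $r\le t$ this gives
\[
\Box\varphi=(\delta^{ij}-y^iy^j)\pa_i\pa_j\varphi+t^{-1}O(|\pa S\varphi|+|\pa\varphi|),
\]
and it bounds $\pa^2\varphi$ by $\nabla_x^2\varphi$ up to the same error. The matrix $\delta^{ij}-y^iy^j$ is at least $\varrho$ times the identity. Multiply by $\varrho^3\Delta\varphi$ and integrate by parts twice over $r\le t$. With all norms taken on this ball,
\[
t\|\varrho^2\pa^2\varphi\|\ls\|\ju\Box\varphi\|+\|\pa S\varphi\|+\|\pa\varphi\| .
\]
By (\ref{red}), Lemma \ref{decay} and (B2), the first term on the right is $\ls\ep t^{-1+3\delta}\|\cD_N\|+\ep t^{-1/2}\log t\ls\ep$. The other two are controlled by $E_*$. To conclude, use $|\pa Z\varphi|\ls t|\pa^2\varphi|+|\pa\varphi|$, $|Z\varphi|\ls t|\pa\varphi|$ and the first Hardy inequality.
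\end{proof}

The Boltzmann equation is differentiated next. Let $\tilde D^I$ be $D^I$ with $S$ replaced by $S+1$, and define $\omega^J$ with the same replacement. Write $\beta^J(p)^\nu=p^\alpha\beta^J_\alpha{}^\nu$ and $\omega^J(p)^{\mu\nu}=p^\alpha\omega^J_\alpha{}^{\mu\nu}$, and set
\begin{gather*}
Y_J=\beta^J(p)^\nu\pa_\nu+\tfrac12\omega^J(p)^{\mu\nu}V_{\mu\nu}=A_J^\nu\pa_\nu+\tfrac12\omega^J(p)^{\mu\nu}D_{\mu\nu},\\
A_J^\nu=\beta^J(p)^\nu-x_\mu\omega^J(p)^{\mu\nu}.
\end{gather*}
Then $X=p^\mu\pa_\mu+Y_\emptyset$. Lorentz covariance and (\ref{leib}) give
\begin{equation}\label{Bcomm}
XD^If=\sum_{J\sqcup K=I}Q(\tilde D^Jf,D^Kf)-\sum_{J\sqcup K=I,\ J\ne\emptyset}Y_JD^Kf .
\end{equation}
Let $\varpi=(t-x\cdot\hat p)/\tau^2\ge1/(2t)$. This is the rate at which $\log\tau$ increases along a free particle path.

\begin{Lemma}\label{transport}
In $u\ge1$, for $|J|\le N-5$ and $|I|\le N$,
\[
|A_J|+\tau|\omega^J(p)|\ls\ep\,\tau^\kappa u^{-\flat J}\varpi p^0,\qquad
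X\Omega_I\le-\tfrac\kappa4\,\varpi p^0\sqrt\Lambda\,\Omega_I .
\]
\end{Lemma}
\begin{proof}
Put $\theta^2=1-\hat p\cdot x/r$. Then $p^\mu/p^0=-\ell^\mu+\mathbf d^\mu$, with $|\mathbf d|\le\sqrt2\,\theta$ and $\ell_\mu\mathbf d^\mu=\theta^2$. Also
\[
x^\mu=-r\ell^\mu+u\delta_0^\mu,\qquad\varpi\tau^2=u+r\theta^2\gtrsim\theta\tau .
\]
With $l=h^J$ one has $2\omega^J_{\alpha\mu\nu}=\pa_\nu l_{\alpha\mu}-\pa_\mu l_{\alpha\nu}$, up to terms at least quadratic in $h$. By (\ref{n1}) and Lemma \ref{decay},
\begin{equation}\label{om}
2\omega^J(p)_{\mu\nu}/p^0=\ell_\nu\dot l_{\mu\alpha}\mathbf d^\alpha-\ell_\mu\dot l_{\nu\alpha}\mathbf d^\alpha+O(\ep v^{-2+6\delta}\ju^{-\flat J}).
\end{equation}
Contract with $x^\mu$ and use (\ref{n1}) once more. Then
\[
|x^\mu\omega^J(p)_{\mu\nu}|/p^0\ls(u+r\theta^2)|\pa l|+\ep t^{-1+6\delta}u^{-\flat J}.
\]
The first claim follows, since $\tau^2|\pa l|+t|\beta^J|\ls\ep t^{3\delta}u^{-\flat J}$ and $t^{6\delta}\le\tau^\kappa$.

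By the antisymmetry of $\omega$, $X\log\tau=\varpi p^0-x_\nu\beta(p)^\nu/\tau^2$. Moreover
\[
|x_\nu\beta(p)^\nu|/p^0\ls t|\beta_{\ell\ell}|+(t\theta+u)|\beta|\ls\ep\varpi\tau^2 .
\]
Thus $X\log\tau=(1+O(\ep))\varpi p^0$. The first claim gives
\[
|Xp^0|\ls\ep\varpi(p^0)^2,\qquad|X\zeta|=|A_\emptyset^\nu\pa_\nu\zeta|\ls\ep\tau^\kappa\varpi(p^0)^2 .
\]
Hence $X\Lambda\le-\frac\kappa2\varpi p^0(\Lambda-1)$, which implies the second claim.
\end{proof}

\begin{Lemma}\label{matter}
$\cE_{N-5}\ls\ep^2$ and $\cE_N\ls\ep^2t^{1/2+}$.
\end{Lemma}
\begin{proof}
Let $W$ be $W_i$ or $e^{0.95\sqrt\Lambda}$. Apply (\ref{KS}) with $m=1$ to $(t/\tau)^2\int p^0W^2(D^Kf)^2d\pi$. By (\ref{leib}) and (\ref{wt}),
\begin{equation}\label{sob}
\sup_x\|WD^Kf\|_{L^2_p}\ls t^{-3/2+}\sum_{|J|\le|K|+3}\|\Lambda^CWD^Jf\|_{L^2_{x,p}} .
\end{equation}
In particular $\sup_x[D^Jf]\ls\ep t^{-3/2+}$ for $|J|\le N-8$, by (\ref{bra}) and (B3). Note also that
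\[
t^{-i}|V^iD^Kf|\ls\sum_{|J|\le|K|+i}|D^Jf|,
\]
since $V_{\mu\nu}=D_{\mu\nu}-Z_{\mu\nu}$.

Let $j=N-5$ or $j=N$. By Liouville's theorem,
\[
\frac d{dt}\iint G\,(Xt)\sqrt{-\det g}\,d\pi\,dx=\iint XG\,\sqrt{-\det g}\,d\pi\,dx,
\]
and $Xt=(1+O(\ep))p^0$. Take $G=\sum_{|I|\le j}(\Omega_ID^If)^2$. By Lemma \ref{transport}, the weights contribute the damping term $-\frac\kappa2\varpi p^0\sqrt\Lambda\,G$. It remains to estimate the terms of (\ref{Bcomm}). Write $i=|I|$.

\emph{Transport terms.} If $|J|\le N-5$, Lemma \ref{transport} gives
\[
\Omega_I|Y_JD^Kf|\ls\ep\varpi p^0u^{-\flat J}\tau^{\kappa(1-\sharp J)}\sqrt G\le\ep\varpi p^0(1+\tau^\kappa/u)\sqrt G .
\]
The last bracket is large only for $u\le\tau^\kappa$. There (\ref{wt}) gives $\Lambda^3\gtrsim t^{1-5\kappa}\ge t^{6\kappa}$, so such particles lie in the tail. Thus $1+\tau^\kappa/u\ls\sqrt\Lambda$ everywhere, and the damping absorbs these terms.

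If $|J|>N-5$, which occurs only for $j=N$, then $|K|\le4$ and
\[
|Y_JD^Kf|\ls p^0t^{1+}\cH\sum_{|K'|\le5}|D^{K'}f| .
\]
The weights $W_0,\dots,W_8$ exceed $W_i$ by a high power of $\Lambda$. So Lemma \ref{energy}(b), (\ref{wt}), (\ref{sob}) and (B3) bound the contribution by $\ep^2t^{-1/2+}\cE_N$.

\emph{Collision terms.} These are $\cB(a;F,D^If)$ with $W=W_i$, $a=\tilde D^Jf$ and $F=D^Kf$. They are integrated in $x$ against $\Upsilon=\tau^{-2\kappa(1+\sharp I)}\sqrt{-\det g}$. There are four cases.
\begin{itemize}
\item If $J=\emptyset$, use Lemma \ref{coll}(b) and $f\ge0$.
\item If $2\le|J|\le N-8$, use Lemma \ref{coll}(a) with $[a]$ in $L^\infty_x$. Since $|K|\le i-2$, one has $\big\||F|_2\big\|\ls t^{0+}\cE_j$.
\item If $|J|>N-8$, use Lemma \ref{coll}(a) with $[a]$ in $L^2_x$. Now $|K|+5\le\min(N-5,i-2)$, so (\ref{sob}) gives $\sup_x|F|_2\ls\ep t^{-3/2+}$.
\item If $|J|=1$, let $D$ be the letter of $J$. Then $D^If=DF+F_*$, where $F_*$ is a combination of derivatives of $f$ of order less than $i$. The term $\cB(a;F,F_*)$ is estimated by Lemma \ref{coll}(c), (d) and polarization.
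\end{itemize}
In the last case the term $\cB(a;F,DF)$ remains. By (\ref{leib}),
\[
Z\,\cB(a;F,F)=\cB(a;DF,F)+\cB(a;F,DF)+\cB(Da;F,F)+\cB_{D(W^2)}(a;F,F).
\]
Lemma \ref{coll}(c), (d) then show that
\[
|2\cB(a;F,DF)-Z\,\cB(a;F,F)|\ls t^{0+}([a]+[Da])\,|F|_1(|F|_1+|DF|_0).
\]
Integrate $\Upsilon Z\,\cB(a;F,F)$ by parts in spacetime. One has $|Z\Upsilon|\ls1$, and the coefficients of $Z$ are $O(t)$. By Lemma \ref{coll}(d), the boundary terms are $\ls\ep t^{-1/2+}\cE_j^2$. In all four cases the other terms contribute at most $\ep t^{-3/2+}\cE_j^2$ per unit time.

Altogether
\[
\cE_j(t)^2\ls\ep^4+\ep\,\cE_j(t)^2+\mathbf 1_{j=N}\,\ep^2t^{1/2+}\cE_N(t),
\]
and the lemma follows.
\end{proof}

The growth in Lemma \ref{matter} has to be removed from the source of Einstein's equations.

\begin{Lemma}\label{source}
$\|\Theta^I\|\ls\ep^2t^{-1+}$ for $|I|\le N$, $\ \|\Theta^I\|\ls\ep^2t^{-3/2}$ for $I\in\mathcal A$, and $|\Theta^I|\ls\ep^2t^{-3}$ for $|I|\le N-3$.
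\end{Lemma}
\begin{proof}
Call $\cM=\int\psi f\,d\pi$ a moment if $\psi$ is a smooth function of $p$ with polynomially bounded derivatives, possibly multiplied by a component of $z$. Only finitely many moments occur. By (\ref{leib}), (\ref{wt}), (\ref{vol}), (\ref{sob}) and Lemma \ref{matter},
\begin{equation}\label{mom}
\begin{aligned}
\|(t/u)^4Z^I\cM\|&\ls\ep^2t^{-1+}&&(|I|\le N),\\
(t/u)^4|Z^I\cM|&\ls\ep^2t^{-3+}&&(|I|\le N-8).
\end{aligned}
\end{equation}
If $\flat I>0$, then (\ref{KS}) improves the first bound to $\|(t/u)Z^I\cM\|\ls\ep^2t^{-2+}$.

Now let $\psi=p_\mu p_\nu+\frac12\eta_{\mu\nu}$. Since $S=t(\pa_t+\hat p\cdot\nabla_x)+z\cdot\nabla_x$,
\[
(S+3)\cM=\operatorname{div}_x\int z\psi f\,d\pi+t\int\frac\psi{p^0}\big(Q(f,f)-Y_\emptyset f\big)\,d\pi .
\]
Apply $Z^J$ with $|J|\le N-1$ and $\flat J=0$, multiply by $t/u$, and take the $L^2$ norm.

The divergence contributes $\ep^2t^{-2+}$. After integration by parts in $p$, the term with $Y_\emptyset$ is a sum of products $t\beta\,\pa\cM_1$ and $t\omega\cM_2$ with moments $\cM_1,\cM_2$. These also contribute $\ep^2t^{-2+}$. Indeed, if at most $N-5$ derivatives fall on $\beta$ or $\omega$, use Lemma \ref{decay} and the first bound in (\ref{mom}). Otherwise use Lemma \ref{energy}(b) and the second bound.

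For the collision term, (\ref{post}) gives $|\Av\psi_1'-\psi_1|\ls\vartheta^2(p^0q^0)^C$ for each of the functions $\psi_1(p)$ that arise. By the weak form of $Q$, (\ref{vol}) and (\ref{bra}),
\[
\frac tu\Big|\int\psi_1Q(a,F)\,d\pi\Big|\ls t^{b-4+}\|e^{0.95\sqrt\Lambda}a\|_{L^2_p}\|e^{0.95\sqrt\Lambda}F\|_{L^2_p}.
\]
One of $a,F$ has at most $N/2$ derivatives and is estimated by (\ref{sob}). So this term contributes $\ep^2t\cdot t^{b-4}t^{-3/2}t^{1/2+}=\ep^2t^{b-4+}$. Since $b<5/2$, there is $\lambda>0$ such that
\[
\|(t/u)(S+3)Z^J\cM\|\ls\ep^2t^{-3/2-\lambda}.
\]

Put $m(t,y)=(1-|y|)^{-1}t^3(Z^J\cM)(t,ty)$. The last bound says that $\|t\pa_tm\|_{L^2_y}\ls\ep^2t^{-\lambda}$. Hence $m$ is $O(\ep^2)$ in $L^2_y$, and
\[
\|(t/u)Z^I\cM\|\ls\ep^2t^{-3/2}\qquad(I\in\mathcal A).
\]
Applying (\ref{KS}) to $(t/\tau)Z^I\cM$ gives $|Z^I\cM|\ls\ep^2t^{-3}$ for $|I|\le N-3$.

The coordinate components of $\Theta$ are these moments multiplied by smooth functions of $h$. The pointwise claim follows from (\ref{weak}). In the $L^2$ claims, the terms with more than $N-4$ derivatives on $h$ are $O(\ep^2t^{-2+})$, by Lemma \ref{energy}(b) and (\ref{mom}).
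\end{proof}

Theorem \ref{main} can now be proved. Lemmas \ref{energy}(a) and \ref{source} give $E_*\ls\ep^2t^\delta$ and $E\ls\ep^2t^{\gamma/2}$. Together with Lemmas \ref{decay}, \ref{matter} and \ref{source}, this improves (B1)--(B3) for small $\ep$. By Proposition \ref{local} the truncated solutions are global, and they obey all the estimates above uniformly in $n$.

By Sobolev's inequality, a subsequence converges locally in $C^{10}$. By (\ref{sob}) and the spare powers of $\Lambda$, it also converges in the norms $[\,\cdot\,]$ and $|\cdot|_2$, with $W=e^{\sqrt\Lambda}$. The proof of Lemma \ref{coll}(a) shows that the angles $\vartheta\le\vartheta_0$ contribute a term which tends to zero with $\vartheta_0$, uniformly in $n$. So the limit solves (\ref{EB}) with the full cross section and inherits the estimates.

For uniqueness, let $(g_1,f_1)$ be this solution and $(g_2,f_2)$ another one. The difference $F=f_1-f_2$ satisfies
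\[
X_1F=Q(f_1,F)+Q(F,f_2)-(X_1-X_2)f_2 .
\]
Use the weight $W=e^{\sqrt\Lambda}$, for which $X_1W\le0$. Apply Lemma \ref{coll}(b) to the first term and Lemma \ref{coll}(a) to the second, and add the energy estimate for the difference of the equations (\ref{red}). On bounded time intervals this gives a linear Gr\"onwall inequality for
\[
\|WF\|_{L^2_{x,p}}^2+\|g_1-g_2\|^2+\|\pa(g_1-g_2)\|^2 .
\]
Hence the solutions agree.

Finally, consider a future causal geodesic with affine parameter $\varsigma$ and frame momentum $p$. Formula (\ref{om}) with $J=\emptyset$ holds everywhere and for every causal $p$. With Lemma \ref{decay} it gives
\[
\frac{d\log p^0}{d\varsigma}\ls\ep p^0\big(\theta^2\ju^{-2}+t^{-3/2}\big),\qquad
\frac{du}{d\varsigma}\ge p^0\big(\tfrac12\theta^2-O(\ep)\ju t^{-1-\gamma/2}\big).
\]
Since $\int\ju^{-2}du$ and $\int t^{-1-\gamma/2}dt$ are bounded, so is $p^0$. Therefore $dt/d\varsigma$ is bounded and the geodesic is complete. This ends the proof of Theorem \ref{main}.\qed

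\section{Existence for the truncated cross section}

In this section $n$ is fixed and constants may depend on it. The system under study is (\ref{red}) coupled to $Xf=Q(f,f)$, with the data of section 2. Put
\[
\|k\|_{(m)}=\|(1+r)^{-1}k\|+\|\pa k\|_{H^m},\qquad
\|f\|_{m,A}=\sum_{i+j\le m}\|e^{A\sqrt{p^0}}\nabla_x^iV^jf\|_{L^2_{x,p}} .
\]

\begin{Proposition}\label{local}
There is a unique smooth solution on a maximal interval $[4,T_n)$ on which $|h|<1/100$, and it has the following properties.
\begin{itemize}
\item[(i)] $f\ge0$, and $f$ is supported in the causal future of its initial support.
\item[(ii)] The norms $\|f\|_{m,A}$ and $\|(1+r)^{\gamma-1/2+m}\pa^mk\|$ are finite and continuous in time, for all $m\ge0$ and $A>0$.
\item[(iii)] The gauge condition and Einstein's equations hold.
\item[(iv)] If $T_n<\infty$ and $|h|\le1/200$, then $\|k\|_{(N)}+\|f\|_{N,A}$ is unbounded for every $A>0$.
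\end{itemize}
\end{Proposition}
\begin{proof}
The gain and loss terms $Q^\pm$ are now separately defined. By (\ref{sqrt}) for $\cK=p^0$, and the proof of (\ref{schur}),
\[
\|e^{A\sqrt{p^0}}Q^\pm(a,F)/p^0\|_{L^2_p}\ls\|e^{0.9A\sqrt{p^0}}a\|_{L^2_p}\|e^{A\sqrt{p^0}}F\|_{L^2_p}.
\]
By (\ref{leib}) and Sobolev's inequality in $x$, for $m\ge4$,
\begin{equation}\label{tame}
\|Q^\pm(a,F)/p^0\|_{m,A}\ls\|a\|_{m,0.9A}\|F\|_{m,A},\qquad\|\Theta\|_{H^m}\ls\|f\|_{m,A}.
\end{equation}

After division by $Xt$, the operator $X$ is $\pa_t$ plus a combination of $\nabla_x$ and $V$. The coefficients are smooth functions of $(h,\pa h,\hat p)$. The fields $V$ have bounded divergence, are closed under commutation, and send $\hat p$ to polynomials in $\hat p$. As in \cite{Ca}, let the inverse temperature decrease: take $A(t)=A_0e^{-\lambda t}$, with $\lambda$ a large multiple of $1+\sup|\pa h|$. Then $X(A\sqrt{p^0})\le0$. So the usual $H^m$ estimate for transport equations holds in $\|\cdot\|_{m,A(t)}$, and it involves the metric only through $\|k\|_{(m)}$.

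Define iterates by solving (\ref{red}) with coefficients and sources taken from the previous step, together with
\[
X_jf_{j+1}=Q^+(f_j,f_j)-Q^-(f_j,f_{j+1}).
\]
This scheme preserves $f\ge0$. By (\ref{tame}) and the energy estimate for wave equations, the iterates are bounded in $\|k\|_{(N)}+\|f\|_{N,A(t)}$ on an interval whose length depends only on the initial value of this norm and on $A$. On a possibly shorter such interval they contract with one derivative less. This gives existence, uniqueness and (iv). Since $Q$ is local in $(t,x)$ and the characteristics are timelike, (i) follows too.

For $m>N$ the same estimates are linear in the norms of order $m$, once those of order $m-1$ are known. By (\ref{tame}) they are linear in $\|f\|_{m,A(t)}$, once $\|f\|_{m,0.9A(t)}$ is known. They are also linear in the norms of $k$ with the weights in (ii), once the unweighted norms and the weighted norms of lower order are known. Induction, with the weights first truncated, proves (ii).

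Finally $\int p_\mu Q(f,f)\,d\pi=0$, so the energy-momentum tensor is divergence free. By the Bianchi identity, $\Gamma_\mu(g)-\Gamma_\mu(\mathring g)$ solves a homogeneous linear wave equation. Its data vanish by the choice of $\pa_tk_{0\mu}$ and by the constraint equations, as in the collisionless case \cite{Ri}. This proves (iii).
\end{proof}

\end{document}
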